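\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\GI}{\mathsf{GI}}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\sm}{\setminus}

\title{Graph Isomorphism Parameterized by an\\ Excluded Subdivision of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bulian and Dawar proved that, for each fixed $d$, graph canonisation is $\FPT$ parameterized by elimination distance to degree $d$. For $d\ge3$, the graphs with a given value of this parameter exclude a subdivision of some graph of maximum degree $d+1$. We show that this property alone suffices. For every graph $H$ of maximum degree $d+1\ge4$, isomorphism and canonisation of graphs containing no subdivision of $H$ reduce, in time $f(H)\,n^{O(1)}$, to the same problems on graphs of maximum degree $d$. Those graphs themselves contain no subdivision of $H$, so the problems are equivalent. We obtain an isomorphism test running in time $f(H)\,n^{\polylog d}$, or $f(H)\,n^{O(\log d)}$ using a recent algorithm for bounded degree. In earlier algorithms the exponent grows with the number of vertices of $H$.
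\end{abstract}

\section{Introduction}

The graph isomorphism problem ($\GI$) has a quasipolynomial algorithm~\cite{Babai}, but polynomial-time algorithms are known only for restricted classes. Graphs of maximum degree $d$ can be compared, and canonised, in time $n^{O(d)}$~\cite{Luks,BL}. For isomorphism, Grohe, Neuen and Schweitzer~\cite{GNS} lowered the exponent to $\polylog d$, and a recent preprint of Hajiaghayi and JafariRaviz~\cite{HJ} lowers it to $O(\log d)$. Whether $\GI$ is $\FPT$ parameterized by $d$ is a long-standing question~\cite{GN}. In contrast, Lokshtanov, Pilipczuk, Pilipczuk and Saurabh showed that canonisation is $\FPT$ parameterized by tree width~\cite{LPPS1}, and later by an excluded minor~\cite{LPPS2}. All of these classes exclude a subdivision of some graph $H$. Under that assumption alone, Grohe and Marx~\cite{GM} gave an algorithm with running time $n^{f(H)}$, and Neuen~\cite{Neuen} one with running time $n^{\polylog |V(H)|}$. In both, the exponent grows with the size of $H$.

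Bulian and Dawar~\cite{BD} found a setting in which degree can be separated from the other sources of complexity. They canonise graphs of \emph{elimination distance} $k$ to degree $d$ in time $f(k,d)\,n^{g(d)}$. These graphs exclude a subdivision of a graph whose size depends on $k$, but whose maximum degree does not.

Our main result (Theorem~\ref{T:main}) achieves this separation for every excluded subdivision. Let $H$ be any graph, let $\Delta(H)$ be its maximum degree, and put $d=\max\{\Delta(H)-1,3\}$. We show that \emph{isomorphism of graphs with no subdivision of $H$ can be decided in time $f(H)\,n^{O(1)}$, given an oracle for isomorphism of graphs of maximum degree $d$}. The oracle is only asked about graphs with at most $f(H)\,n\log n$ vertices. The same holds for canonisation.

This determines the exponent of the problem in terms of the bounded-degree case. A graph of maximum degree $\Delta(H)-1$ contains no subdivision of $H$. So, when $\Delta(H)\ge4$, the best exponent for graphs with no subdivision of $H$ equals the best exponent for degree $\Delta(H)-1$, up to an absolute additive constant. For example, one fixed exponent works for all $H$ of maximum degree $4$. As far as we know, an exponent independent of $|V(H)|$ was previously available for all $H$ of a given maximum degree only when that degree is at most $3$. In that case excluding a subdivision is the same as excluding a minor.

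It also follows that $\GI$ is $\FPT$ parameterized by an excluded topological minor if, and only if, it is $\FPT$ parameterized by maximum degree. This equivalence is suggested, without proof, at the end of the introduction of~\cite{LPPS2}. The route indicated there uses the structure theorem of~\cite{GM}, whose degree bound grows with $|V(H)|$. Finally, the theorem of Bulian and Dawar extends from bounded degree to every target class that excludes a subdivision, and from elimination distance to a smaller parameter based on tree width.

Two limitations should be noted. We do not decide whether $\GI$ is $\FPT$ parameterized by maximum degree. Also, the minor-free algorithm of~\cite{LPPS2} is a subroutine of ours, and its dependence on the parameter is not known to be computable. Our function $f$ inherits this defect. For a family of classes properly containing those of~\cite{BD} we avoid the subroutine and obtain a computable bound (Theorem~\ref{T:computable}).

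The proof builds an isomorphism-invariant tree decomposition, without any guessing. At each step we spread a fixed amount of weight over the remaining graph. Either all large clique minors can be cut away from the weight, which leaves a minor-free bag, or one of them cannot. In the second case we find a canonical set of boundedly many vertices whose deletion leaves every vertex behind a cut of size at most $d$. The resulting bag can have degree much larger than $d$, but we encode it in a graph of degree $d$ whose vertices are short walks between these cuts.

Several ingredients come from earlier work. Cutting off clique minors along minimum separations goes back to Robertson and Seymour~\cite{RS13} and to~\cite{GM}. That cuts of size $\Delta(H)-1$ exist is due to Liu and Thomas~\cite{LT}, and Lemma~\ref{L:apex} is a canonical version of one of their results. The sets called \emph{chips}, and their use in forming a bag, are adapted from Cygan et al.~\cite{CLPPS}. The weighting and the encoding by walks are, to our knowledge, new.

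Sections~\ref{S:prelim} and~\ref{S:known} fix notation and collect the algorithms we call. Section~\ref{S:distance} relates elimination distance to excluded subdivisions. The decomposition is constructed in Section~\ref{S:decomp} and the encoding in Section~\ref{S:encode}. The main result and its consequences are proved in Section~\ref{S:alg}.

\section{Preliminaries}\label{S:prelim}

Graphs are finite and simple, and inputs have $n\ge2$ vertices. Vertices may carry \emph{colours}, which are strings and must be preserved by isomorphisms. We use $\FPT$ to mean that a single algorithm runs in time $f(k)\,n^{O(1)}$, and say explicitly when $f$ is computable. Constants hidden in exponents are absolute. A \emph{complete invariant} for a class is a function that takes the same value on two graphs of the class exactly when they are isomorphic. A \emph{canonical form} is a complete invariant that maps each graph to an isomorphic graph.

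Let $F$ be a graph and $A\subseteq V(F)$. We write $N(A)$ for the set of vertices outside $A$ with a neighbour in $A$, and $N[A]=A\cup N(A)$. Sets $A$ and $A'$ \emph{touch} if $A'$ meets $N[A]$. A set is \emph{connected} if it is nonempty and induces a connected subgraph, and we identify components with their vertex sets. We write $F+A$ for the graph obtained by making $A$ a clique. The \emph{torso} of $B\subseteq V(F)$ is obtained from $F[B]$ by making $N(Q)$ a clique for each component $Q$ of $F\sm B$. We use two inequalities:
\begin{align}
|N(A\cap A')|+|N(A\cup A')|&\le |N(A)|+|N(A')|,\label{E:sub}\\
|N(A\sm N[A'])|+|N(A'\sm N[A])|&\le |N(A)|+|N(A')|.\label{E:pos}
\end{align}
The first is the usual submodularity. The second follows from the inclusion $N(A\sm N[A'])\subseteq (N(A)\sm A')\cup(N(A')\cap A)$ and its symmetric counterpart.

A \emph{$K_t$-model} $\M$ is a family of $t$ disjoint, connected, pairwise touching sets, called \emph{branch sets}. A set \emph{holds} $\M$ if it contains a branch set.

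\begin{lemma}\label{L:model}
Let $\M$ be a $K_t$-model in $F$ and $A\subseteq V(F)$.
\begin{enumerate}
\item If $A$ does not hold $\M$, every branch set disjoint from $N(A)$ is disjoint from $N[A]$.
\item If $A$ holds $\M$, every branch set touches $A$, and those disjoint from $N(A)$ lie inside $A$. Moreover, the sets $M\cap N[A]$, for $M\in\M$, form a $K_t$-model in $F[N[A]]+N(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A connected set avoiding $N(A)$ lies inside $A$ or outside $N[A]$. This gives all but the last claim. For that claim, either $M\subseteq A$, in which case $N[M]\subseteq N[A]$, or every component of $M\cap N[A]$ meets the clique $N(A)$.
\end{proof}

\section{Isomorphism on bounded-degree and minor-free graphs}\label{S:known}

We use the following algorithms as black boxes.

\begin{theorem}\label{T:degree}
Let $d\ge3$. Graphs of maximum degree at most $d$ can be canonised in time $n^{O(d)}$~\cite{BL}. Their isomorphism can be decided in time $n^{O((\log d)^c)}$ for an absolute constant $c$~\cite{GNS}, and in time $n^{O(\log d)}$ by~\cite[Theorem~1.1]{HJ}.
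\end{theorem}

\begin{theorem}\label{T:minor}
There is an algorithm that, given $m$, canonises $K_m$-minor-free graphs in time $f_0(m)\,n^{O(1)}$ for some function $f_0$~\cite[Theorem~1.1]{LPPS2}. Graphs of tree width at most $k$ can be canonised in time $2^{O(k^5\log k)}n^{O(1)}$~\cite{LPPS1}.
\end{theorem}

\begin{theorem}[\cite{RS13}]\label{T:find}
Given a graph and $t$, one can find a $K_t$-model, or decide that there is none, in time $g(t)\,n^{O(1)}$ with $g$ computable.
\end{theorem}

We shall need to remove colours without raising the degree.

\begin{proposition}\label{P:colour}
Consider the class of graphs of maximum degree at most $d\ge3$, or with no $K_m$-minor where $m\ge4$, or of tree width at most $k\ge2$. A complete invariant of a coloured graph $X$ in the class, with $\nu$ vertices and $e$ edges, can be computed in polynomial time from a complete invariant of one uncoloured graph in the class with $O(e\log\nu)$ vertices.
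\end{proposition}
\begin{proof}
Record $\nu$, the sorted list of colours in use, and the multiset of colours of isolated vertices. Delete the isolated vertices. Replace each colour by its rank in the list, written with $\mu=\lceil\log_2\nu\rceil+1$ bits. Subdivide every edge twice. For each subdivision vertex $y$, with original neighbour $u$, add a path $y\,a_1\cdots a_{\mu+1}$ and a triangle on $a_{\mu+1}$ and two further vertices. Attach a leaf to $a_i$ if the $i$th bit of the colour of $u$ is $1$.

New vertices have degree at most $3$, and the uncoloured result lies in the same class. Its only triangles are the added ones. Walking back from them identifies the bits, the subdivision vertices and hence the original vertices. So the result and the recorded data determine $X$ up to isomorphism.
\end{proof}

\section{Elimination distance and excluded subdivisions}\label{S:distance}

Let $\C$ be a class of graphs. The \emph{elimination distance} of a connected graph $G$ to $\C$ is $0$ if $G\in\C$. Otherwise it is one more than the least elimination distance of a graph $G\sm v$. For a disconnected graph one takes the maximum over the components. Bulian and Dawar~\cite{BD} consider the class $\C_d$ of graphs of maximum degree at most $d$. The next parameter is due to Eiben et al.~\cite{EGHK}.

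\begin{definition}
A graph $G$ has \emph{$\C$-tree width} at most $k$ if there is $X\subseteq V(G)$ such that the torso of $X$ has tree width at most $k$ and every component of $G\sm X$ induces a graph in $\C$.
\end{definition}

\begin{remark}
Elimination distance at most $k$ implies $\C$-tree width at most $k$, since the torso of the eliminated vertices has tree-depth at most $k$. The converse fails: trees have $\C_d$-tree width at most $1$, and unbounded elimination distance to $\C_d$.
\end{remark}

\begin{proposition}\label{P:exclude}
Suppose no graph in $\C$ contains a subdivision of $H$. From $H$ and $k$ one can compute a graph $H_k$ with $\Delta(H_k)\le\max\{\Delta(H),3\}$ such that no graph of $\C$-tree width at most $k$ contains a subdivision of $H_k$.
\end{proposition}
\begin{proof}
Subdivide every edge of $H$ once. Join one vertex of degree at most $2$ from each component to its own vertex of a long new path. This gives a connected graph with at least $k+1$ vertices of degree at most $2$. Take $k+2$ copies of it, and join each pair of copies by an edge, using only such vertices and each at most once. Call the result $H_k$.

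If $G$ contains a subdivision of $H_k$, it has a $K_{k+2}$-model in which each branch set contains a subdivision of $H$. Suppose $X$ witnesses $\C$-tree width at most $k$. Extend a tree decomposition of its torso, of width at most $k$, by a leaf bag $N[Q]$ for each component $Q$ of $G\sm X$. This is possible because $N(Q)$ is a clique of the torso, which also shows $|N(Q)|\le k+1$. By the Helly property of subtrees, some bag meets all $k+2$ branch sets. It must be a bag $N[Q]$, and some branch set avoids $N(Q)$. That branch set lies in $Q$, a contradiction.
\end{proof}

\section{A canonical decomposition}\label{S:decomp}

Throughout Sections~\ref{S:decomp} and~\ref{S:encode}, $H$ is a graph with $h$ vertices and $G$ is a graph containing no subdivision of $H$. We put
\[
d=\max\{\Delta(H)-1,3\},\quad r=h(d+1),\quad b=r^{r+1}+1,\quad z=2hrb^4,\quad s=5z,\quad t=2s.
\]
We call a procedure \emph{efficient} if it runs in time $g(h)\,n^{O(1)}$ with $g$ computable.

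A \emph{piece} is a connected set $K\subseteq V(G)$ with $|N_G(K)|<s$. Fix a piece $K$, and let $S=N_G(K)$ and $F=G[K\cup S]$. Neighbourhoods are taken in $F$ unless stated otherwise. Our aim is a \emph{bag} $B$, with $S\subseteq B\subseteq V(F)$, such that every component of $F\sm B$ is a piece properly contained in $K$. The bag must be \emph{canonical}: an isomorphism between two pairs $(F,S)$ must carry one bag to the other.

Give each vertex of $S$ weight $1$ and each vertex of $K$ weight $(s-|S|)/|K|$. The total weight is then $s$. Write $w(A)$ for the weight of $A\subseteq V(F)$, and define
\[
\varphi(A)=|N(A)|+w(A).
\]
Since weights are nonnegative, \eqref{E:sub} and~\eqref{E:pos} hold with $\varphi(\cdot)$ in place of $|N(\cdot)|$. Every vertex of $S$ has a neighbour in $K$, so
\begin{equation}\label{E:progress}
\varphi(A)\ge s\quad\text{whenever }K\subseteq A.
\end{equation}

\begin{definition}
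A $K_t$-model $\M$ in $F$ is \emph{central} if $\varphi(A)\ge s$ for every $A$ that holds $\M$. The piece $K$ is \emph{dense} if $F$ has a central $K_t$-model, and \emph{sparse} otherwise.
\end{definition}

Both cases use the following lemma. It is essentially due to Robertson and Seymour~\cite[Section~5]{RS13}, and we include a proof of the form we need. A model is \emph{rooted} at $U$ if it has $|U|$ branch sets, each containing exactly one vertex of $U$.

\begin{lemma}\label{L:rooted}
Let $J$ be a graph and $U\subseteq V(J)$ with $|U|=m$. Let $\M$ be a clique model in $J+U$ with at least $2m$ branch sets. Suppose that
\begin{equation}\label{E:free}
|N_J(A)|\ge m\quad\text{for every }A\subseteq V(J)\sm U\text{ that holds }\M.
\end{equation}
Then $J$ has a model rooted at $U$, and one can be found in polynomial time.
\end{lemma}
\begin{proof}
We use induction on $|V(J)|$, taking neighbourhoods in $J$. Suppose first that there is an edge $uv$ with $u\notin U$ whose ends are not in two different branch sets. Contract it. The new vertex belongs to $U$ if $v$ did, and to the branch set containing $u$ or $v$, if there is one. We still have a model. If \eqref{E:free} still holds, apply induction and undo the contraction.

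Otherwise, let $A$ be the preimage of a set violating~\eqref{E:free}. Then $A$ avoids $U$ and holds $\M$. Contraction shrinks a neighbourhood by at most one, so $U'=N(A)$ has exactly $m$ vertices and contains $u$. Hence some vertex of $U$ lies outside $N[A]$. By Lemma~\ref{L:model}, applied in $J+U$, the traces of the branch sets form a model in $J[N[A]]+U'$. It satisfies~\eqref{E:free} with respect to $U'$, because a trace inside $A$ is a whole branch set. By induction, $J[N[A]]$ has a model rooted at $U'$.

There are $m$ disjoint $U'$--$U$ paths in $J\sm A$. If not, Menger's theorem gives a separator $X$ with $|X|<m$. The set $A$, together with all vertices reachable from $U'\sm X$ in $J\sm(A\cup X)$, then violates~\eqref{E:free}. Adding the paths to the branch sets gives a model rooted at $U$.

Now suppose there is no such edge $uv$. Then each vertex outside $U$ is either isolated or a branch set by itself. The vertices of the second kind form a clique $Q$ with $|Q|\ge m$, since at most $m$ branch sets meet $U$. If some $U_0\subseteq U$ had fewer than $|U_0|$ neighbours in $Q$, then $A=Q\sm N(U_0)$ would be nonempty, with $N(A)\subseteq(Q\cap N(U_0))\cup(U\sm U_0)$. This contradicts~\eqref{E:free}. By Hall's theorem $U$ can be matched into $Q$, and the matching is a rooted model.

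Condition~\eqref{E:free} can be tested by one minimum cut computation per branch set. Each step makes one recursive call, so the proof gives a polynomial-time algorithm.
\end{proof}

\subsection{Sparse pieces}

\begin{lemma}\label{L:laminar}
Let $\M$ be a $K_t$-model in $F$ that is not central. Among the sets that hold $\M$ and minimise $\varphi$ there is a least one, $A_\M$. It is connected, and $F[N[A_\M]]$ has a model rooted at $N(A_\M)$. If $\M'$ is another such model, then:
\begin{enumerate}
\item if $A_{\M'}$ holds $\M$, then $A_\M\subseteq A_{\M'}$;
\item $A_\M$ and $A_{\M'}$ are nested or do not touch.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\varphi(A),\varphi(A')<s$, then every $K_t$-model has a branch set avoiding $N(A)\cup N(A')$, as $t=2s$. So if both sets hold $\M$, their intersection does too, by Lemma~\ref{L:model}. By submodularity the minimisers are closed under intersection, and $A_\M$ exists. It is connected, since its component containing a branch set has no larger value of $\varphi$.

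If $A\subseteq A_\M$ holds $\M$, then $\varphi(A)\ge\varphi(A_\M)$ and $w(A)\le w(A_\M)$. Thus $|N(A)|\ge|N(A_\M)|$, and Lemmas~\ref{L:model} and~\ref{L:rooted} give the rooted model.

Write $A=A_\M$ and $A'=A_{\M'}$. If $A'$ holds $\M$, so does $A\cap A'$. Since $A\cup A'$ holds $\M'$, we have $\varphi(A\cup A')\ge\varphi(A')$. Hence $\varphi(A\cap A')\le\varphi(A)$, and so $A\subseteq A'$. This proves (1).

For (2), we may now assume that neither set holds the other's model. By Lemma~\ref{L:model}, $A\sm N[A']$ holds $\M$ and $A'\sm N[A]$ holds $\M'$. By~\eqref{E:pos} for $\varphi$, both are minimisers. So $A\sm N[A']=A$.
\end{proof}

\begin{lemma}\label{L:sparse}
One can efficiently either find a central $K_t$-model, or decide that $K$ is sparse. In the latter case one can efficiently compute a canonical bag whose torso has no $K_{3s}$-minor.
\end{lemma}
\begin{proof}
Given $\M$, we can test whether it is central, and find $A_\M$ if it is not, in polynomial time. For this, minimise the submodular function $\varphi$ over the supersets of each branch set.

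We maintain a family $\A$, initially empty, of pairwise non-touching sets of the form $A_\M$. Let $T$ be the torso of $V(F)\sm\bigcup\A$. Use Theorem~\ref{T:find} to look for a $K_t$-model in $T$. Suppose there is one. The rooted models of Lemma~\ref{L:laminar} realise all the added edges of $T$ at once, so they turn it into a $K_t$-model $\M$ in $F$. Every branch set of $\M$ has a vertex outside $\bigcup\A$. If $\M$ is central, we stop. Otherwise $A_\M$ has a vertex outside $\bigcup\A$. By Lemma~\ref{L:laminar}(2), each member of $\A$ is contained in $A_\M$ or does not touch it. Add $A_\M$ to $\A$ and discard its proper subsets. As $\bigcup\A$ grows, there are at most $n$ rounds.

Suppose we reach a stage where $T$ has no $K_t$-model. We claim that every $K_t$-model $\M$ in $F$ is held by a member of $\A$. If not, each branch set has a vertex in $T$, and a branch set touching some $A\in\A$ meets $N(A)$. The traces of the branch sets would then form a $K_t$-model in $T$.

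It follows that $K$ is sparse. By Lemma~\ref{L:laminar}(1), $\A$ is exactly the family of maximal sets of the form $A_\M$, so it is canonical. Put
\[
B=S\cup\Big(V(F)\sm\bigcup\A\Big).
\]
A component $Q$ of $F\sm B$ lies in some $A\in\A$ and has $N(Q)\subseteq N(A)\cup(A\cap S)$. So $|N(Q)|\le\varphi(A)<s$, and $Q\ne K$ by~\eqref{E:progress}. Deleting $S$ from the torso of $B$ leaves a subgraph of $T$. Hence that torso has no $K_{t+s}$-minor.
\end{proof}

\subsection{Dense pieces}

Suppose now that $K$ is dense, and fix a central model $\M$. Call a set \emph{small} if it does not hold $\M$. Subsets of small sets are small.

\begin{lemma}\label{L:small}
Let $|N(A)|,|N(A')|<s/2$. If $A$ is small then $w(A)\le|N(A)|$, and otherwise $w(A)>s/2$. If $A$ and $A'$ are small, so is $A\cup A'$.
\end{lemma}
\begin{proof}
If $A$ is small, then $V(F)\sm N[A]$ holds $\M$, and its neighbourhood lies in $N(A)$. So $s\le|N(A)|+s-w(A)$. If $A$ is not small, then $w(A)\ge s-|N(A)|>s/2$. For the last claim, a branch set avoiding $N(A)\cup N(A')$ does not touch $A\cup A'$.
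\end{proof}

Thus, for sets with fewer than $s/2$ neighbours, being small does not depend on the choice of $\M$. All our constructions involve only such sets, and this makes them canonical.

Let $Y\subseteq V(F)$ with $|Y|\le z$, and let $1\le q\le r$. Note that $z+r<s/2$. For $A$ disjoint from $Y$, write $\partial A=N(A)\sm Y$.

\begin{definition}
A \emph{$(Y,q)$-pocket} is a small connected set $A$, disjoint from $Y$, with $|\partial A|\le q$. A \emph{$(Y,q)$-chip} is an inclusion-maximal $(Y,q)$-pocket.
\end{definition}

Fix $Y$ and $q$, and let $X$ be a connected set contained in some pocket. Among the pockets containing $X$ with the least value of $|\partial(\cdot)|$, let $\cl(X)$ be a maximal one. Let $A$ be any pocket containing $X$. Then $|\partial(A\cap\cl(X))|\ge|\partial\cl(X)|$, since otherwise the component of $A\cap\cl(X)$ containing $X$ would be a better choice. By~\eqref{E:sub} in $F\sm Y$ and Lemma~\ref{L:small}, $A\cup\cl(X)$ is a pocket with $|\partial(A\cup\cl(X))|\le|\partial A|$. Hence $\cl(X)$ is unique, and it lies in every chip containing $X$.

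A sequence $v_0,\dots,v_j$ is an \emph{address} if the sets
\[
X_0=\cl(\{v_0\}),\qquad X_i=\cl(X_{i-1}\cup\{v_i\})\quad(1\le i\le j)
\]
are all defined and $v_i\in\partial X_{i-1}$ for $i\ge1$. We say that the address \emph{leads to} $X_j$. An address leading to a chip cannot be extended.

\begin{lemma}\label{L:chips}
\begin{enumerate}
\item Addresses have at most $q+1$ terms. For every chip $C$ and $v\in C$, some address starting with $v$ leads to $C$.
\item If a pocket $X$ touches a chip $C$ and $X\not\subseteq C$, then $X$ meets $\partial C$, and $\partial X$ has both a vertex in $C$ and a vertex outside $C$.
\item Each vertex lies in at most $q^q$ chips. Each chip touches at most $b$ chips, including itself.
\item All chips and addresses can be listed efficiently.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The maximality of $X_{i-1}$ gives $|\partial X_i|>|\partial X_{i-1}|$, which bounds the length. Start with $v_0=v$, so that $X_0\subseteq C$. While $X_i\ne C$, the connected set $C$ contains some $v_{i+1}\in\partial X_i$, and then $X_{i+1}\subseteq C$.

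(2) By maximality, $C\not\subseteq X$. The two sets are connected and touch, so each meets the boundary of the other. If $\partial X\subseteq C$, then $\partial(C\cup X)\subseteq\partial C$, and $C\cup X$ is a larger pocket than $C$.

(3) The addresses starting with $v$ form a tree of depth at most $q$, with at most $q$ children per node. Those leading to chips are leaves. By (2), any other chip touching $C$ contains a vertex of $\partial C$.

(4) A set with fewer than $t$ neighbours is small exactly when some branch set does not touch it, and for a pocket we may take this branch set disjoint from $Y$. So $\cl(X)$ is found by computing, for each branch set $M$ avoiding $Y\cup N[X]$, the minimum $X$--$M$ vertex cut in $F\sm Y$ closest to $M$. This lets us list all addresses, and the chips are the maximal pockets to which they lead.
\end{proof}

The next lemma is the only place where we use that $H$ is excluded.

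\begin{lemma}\label{L:fan}
Let $|Y|<h$ and let $W\subseteq V(F)\sm Y$ have $h$ vertices. There is a small set $A$, disjoint from $Y$, such that $I=A\cap W$ is nonempty and $|\partial A\sm W|<(d+1)|I|$. In particular, every component of $A$ is a $(Y,r)$-pocket.
\end{lemma}
\begin{proof}
Form $J$ from $F\sm Y$ by replacing each vertex of $W$ with $d+1$ non-adjacent copies having the same neighbours. Let $U$ be the set of all $r$ copies. The branch sets avoiding $Y\cup W$ form a model in $J$, and there are at least $2r$ of them.

Suppose $J$ has a model rooted at $U$. Identify $V(H)$ with $W$. As $\Delta(H)\le d+1$, we can give each edge $xy$ of $H$ its own copy of $x$ and its own copy of $y$. Join these copies by a path inside their two branch sets. The paths are disjoint and meet $U$ only at their ends. So they form a subdivision of $H$ in $F$, a contradiction.

By Lemma~\ref{L:rooted}, there is therefore a set $A^*\subseteq V(F)\sm(Y\cup W)$ that holds $\M$ and has $|N_J(A^*)|<r$. Let $A=V(F)\sm(Y\cup N[A^*])$. This set is small, because it does not touch $A^*$. Also $\partial A\subseteq\partial A^*$ and $I=W\sm\partial A^*$. Now
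\[
|\partial A^*\sm W|+(d+1)(h-|I|)=|N_J(A^*)|<(d+1)h.
\]
This gives the stated inequality, and with it $I\neq\emptyset$. Finally, $|\partial A|<(d+1)|I|+h-|I|\le r$.
\end{proof}

\begin{lemma}\label{L:apex}
One can efficiently compute a canonical set $Z$, with $|Z|\le z$, such that every vertex of $F\sm Z$ lies in a $(Z,d)$-pocket.
\end{lemma}
\begin{proof}
Let $Y$ be the set of vertices lying in no $(\emptyset,r)$-pocket. Lemma~\ref{L:fan}, applied with the empty set, shows that $|Y|<h$. Every other vertex $v$ lies in a $(Y,r)$-pocket: delete $Y$ from an $(\emptyset,r)$-pocket containing $v$ and take the component of $v$. In the rest of this proof, chips are $(Y,r)$-chips.

Call $v\notin Y$ \emph{bad} if it lies in no $(Y,d)$-pocket. Call $u$ and $v$ \emph{close} if some chip touches both a chip containing $u$ and a chip containing $v$. We claim that there is no set $W$ of $h$ bad vertices, no two of them close.

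Given such a $W$, take $A$ and $I$ from Lemma~\ref{L:fan}. For $v\in I$, let $A_v$ be the component of $A$ containing $v$. It lies in a chip, and $|\partial A_v|\ge d+1$ because $v$ is bad. The set $A_v\cup\partial A_v$ contains no other vertex of $W$, as that vertex would be close to $v$. The sets $\partial A_v$ for different $v\in I$ are disjoint, as a chip containing a common vertex would make two vertices of $W$ close. Hence $|\partial A\sm W|\ge(d+1)|I|$. This contradiction proves the claim.

So a maximal set $W_0$ of pairwise non-close bad vertices has fewer than $h$ elements. Every chip containing a bad vertex is within three touching steps of a chip meeting $W_0$. By Lemma~\ref{L:chips}(3), there are at most $hb^4$ such chips. Define
\[
Z=Y\cup\bigcup\{\partial C: C\text{ is a chip containing a bad vertex}\}.
\]
This definition does not involve $W_0$, so $Z$ is canonical. Also $|Z|\le h+rhb^4\le z$.

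Let $v\notin Z$. If $v$ is bad, its component in $F\sm Z$ lies inside a chip, so it is a $(Z,d)$-pocket with empty boundary. Otherwise, delete $Z$ from a $(Y,d)$-pocket containing $v$ and take the component of $v$.
\end{proof}

From now on, pockets, chips, addresses and $\partial$ all refer to the pair $(Z,d)$. Define
\[
P=S\cup Z,\qquad R=\bigcup_{C\text{ a chip}}\partial C,\qquad B=P\cup R,\qquad L(C)=R\cap(C\cup\partial C).
\]
Each vertex of $L(C)$ is on the boundary of a chip touching $C$, so $|L(C)|\le db$. The set $R$ is nonempty, because the component of $F\sm Z$ that holds $\M$ properly contains a chip. Call a subset of $B$ \emph{local} if it lies in $P\cup L(C)$ for some chip $C$.

\begin{lemma}\label{L:dense}
The set $B$ is a canonical bag and can be computed efficiently. Every vertex and edge of $F[B]$ is local, and so is $N(Q)$ for every component $Q$ of $F\sm B$.
\end{lemma}
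\begin{proof}
Let $C$ be a chip meeting $Q$. As $N(C)\subseteq B$, we have $Q\subseteq C$, and so
\[
N(Q)\subseteq Z\cup(S\cap C)\cup L(C).
\]
By Lemma~\ref{L:small}, $|S\cap C|\le w(C)\le|N(C)|\le z+d$. Hence $|N(Q)|\le 2z+d+db<s$. Also $\varphi(C)\le2|N(C)|<s$, so $Q\ne K$ by~\eqref{E:progress}. Finally, a vertex $u\in B\sm P$ lies in some chip $C$. Then $u$ and all its neighbours in $B$ lie in $P\cup L(C)$.
\end{proof}

\section{Encoding a dense bag in degree $d$}\label{S:encode}

A \emph{labelling} of a bag $B$ assigns a string $\chi(\tau)$ to each nonempty tuple $\tau$ of fewer than $s$ distinct vertices of $B$. Two labelled bags are \emph{isomorphic} if some bijection between them preserves all labels. A labelling of a dense bag is \emph{local} if the entries of every tuple with a nonempty label form a local set.

\begin{proposition}\label{P:encode}
Let $\chi$ be a local labelling of the bag of a dense piece, and let $\pi$ be an ordering of $P$. One can efficiently construct a coloured graph $\Sigma$ of maximum degree at most $d$, with at most $g(h)\,n$ vertices for a computable $g$, such that:
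\begin{enumerate}
\item the isomorphism type of $\Sigma$ depends only on that of $(F,S,\chi,\pi)$;
\item if two graphs $\Sigma$ and $\Sigma'$ so constructed are isomorphic, then so are the labelled bags.
\end{enumerate}
\end{proposition}
\begin{proof}
A \emph{route} from a chip $C$ to a chip $C'$ consists of $C$ together with an address $v_0,\dots,v_j$ that leads to $C'$ and has $v_0\in\partial C$. Its \emph{name} is $v_0$. By Lemma~\ref{L:chips}(1), for every $v\in C'\cap\partial C$ there is a route from $C$ to $C'$ with name $v$. So the set of all names is $R$. By Lemma~\ref{L:chips}(2), any two distinct touching chips are joined by routes in both directions.

A \emph{tour} is a nonempty sequence of at most $2db$ routes, each starting at the chip where the previous one ends. It is \emph{closed} if it ends where it starts. The \emph{rotation} of a closed tour $\rho_1\rho_2\cdots\rho_m$ is $\rho_2\cdots\rho_m\rho_1$. We need two facts.
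\begin{enumerate}
\item[(a)] Any two routes with the same name, equal or not, lie on a common closed tour.
\item[(b)] Every local set is covered by $P$ and the names on one closed tour.
\end{enumerate}
For (a), let $\rho_i$ go from $C_i$ to $C_i'$, for $i=1,2$, with common name $v$. Then $v\in C_1'\cap\partial C_2$ and $v\in C_2'\cap\partial C_1$. So there are routes from $C_1'$ to $C_2$ and from $C_2'$ to $C_1$, giving a closed tour of four routes.

For (b), let $v\in L(C)$. If $v\in\partial C$, leave $C$ by a route named $v$ and come straight back. If $v\in C\cap\partial C'$, go to $C'$ and come back by a route named $v$. Concatenating these trips takes at most $2|L(C)|\le2db$ routes. If $L(C)$ is empty, any closed tour will do, and one exists as $R\neq\emptyset$.

\emph{The construction.} Write each tour as its starting chip followed by the terms of its addresses. Call the prefixes of these words \emph{nodes}. They form a forest whose roots are the chips. An address leading to a chip cannot be extended, so a node splits uniquely into complete routes and at most one incomplete route.

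For a non-root node $p$, let $D(p)$ be the chip at which its last route, complete or not, starts. Let $X(p)$ be the pocket to which the address of that route leads. Every child of $p$ has the form $pv$ with $v\in\partial X(p)$. The pocket $X(p)$ contains a vertex of $\partial D(p)$. So Lemma~\ref{L:chips}(2) gives
\begin{equation}\label{E:split}
|\partial X(p)\cap D(p)|\le d-1\quad\text{and}\quad|\partial X(p)\sm D(p)|\le d-1.
\end{equation}

The graph $\Sigma$ is built as follows.
\begin{itemize}
\item Each root is a vertex of colour $0$.
\item Each other node $p$ gives vertices $p^1,\dots,p^5$ of colours $1,\dots,5$, with edges $p^1p^2$, $p^2p^3$, $p^3p^4$ and $p^3p^5$. The colour of $p^1$ also records whether $p$ is a tour, that is, whether its last route is complete.
\item For a child $pv$ of $p$, the vertex $(pv)^1$ is joined to $p$ if $p$ is a root. Otherwise it is joined to $p^4$ if $v\in D(p)$, and to $p^5$ if not.
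\item Each closed tour $p$, with rotation $\tilde p$, gives a vertex $p^6$ of colour $6$, joined to $p^1$ and $\tilde p^{\,2}$. Consider the sequence consisting of $\pi$ followed by the names on $p$. The colour of $p^6$ also records $|P|$, which positions of this sequence hold equal vertices, and the label of every tuple of positions on which $\chi$ is defined.
\end{itemize}
A root has degree at most $d$. By~\eqref{E:split}, so do $p^4$ and $p^5$. Rotation permutes the closed tours, so all other vertices have degree at most $3$. There are at most $bn$ chips. The trees have branching at most $d$ and depth at most $2db(d+1)$, which gives the size bound. Everything used is canonical, so (1) holds.

\emph{Proof of (2).} Let $\psi$ be an isomorphism from $\Sigma$ to $\Sigma'$. The colours force $\psi$ to induce an isomorphism of the forests of nodes that preserves tours, closed tours and rotation. Routes are the tours with no shorter tour as a prefix, so $\psi$ induces a bijection on routes.

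Let $\rho_1\cdots\rho_m$ be a closed tour. Its image is a closed tour of $m$ routes, and the first of them is $\psi(\rho_1)$. Applying this observation to the successive rotations gives
\[
\psi(\rho_1\cdots\rho_m)=\psi(\rho_1)\cdots\psi(\rho_m).
\]
Define $\alpha\colon B\to B'$ by sending the name of each route $\rho$ to the name of $\psi(\rho)$, and the $i$th term of $\pi$ to the $i$th term of $\pi'$. By (a), every coincidence between two names, or between a name and a term of $\pi$, is recorded in the colour of a closed tour. So it also holds for the images, and $\alpha$ is well defined. The same construction applied to $\psi^{-1}$ gives the inverse of $\alpha$.

By (b), the label of every tuple whose entries form a local set is recorded in the colour of a closed tour. So both $\alpha$ and $\alpha^{-1}$ preserve all nonempty labels. Hence $\alpha$ is an isomorphism of labelled bags.
\end{proof}

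\section{Canonisation parameterized by an excluded subdivision}\label{S:alg}

We first compute a complete invariant, working up the decomposition as in the classical algorithm for trees~\cite{AHU}.

\begin{proposition}\label{P:invariant}
Let $d=\max\{\Delta(H)-1,3\}$. Suppose we have an oracle for a complete invariant of uncoloured graphs of maximum degree at most $d$, with values of polynomial length. Then a complete invariant of coloured graphs with no subdivision of $H$ can be computed in time $f(H)\,n^{O(1)}$, with queries of at most $f(H)\,n\log n$ vertices. The function $f$ is computable from the function $f_0$ of Theorem~\ref{T:minor}.
\end{proposition}
\begin{proof}
The components of $G$ are pieces. Given a piece $K$, compute its bag $B$ by Lemma~\ref{L:sparse} or Lemma~\ref{L:dense}. Call the components of $G[K\sm B]$ its \emph{children}. They are smaller pieces, and they have nonempty neighbourhoods since $K$ is connected. Repeating this gives a canonical laminar family of at most $2n$ pieces.

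We assign a \emph{type} to each pair $(K,\sigma)$, where $K$ is in this family and $\sigma$ is an ordering of $N_G(K)$. Round $m$ treats the pieces of size $m$, for $m=1,\dots,n$. For such a pair, label the bag $B$ as follows. The label $\chi(\tau)$ records:
\begin{itemize}
\item the multiset of types of the pairs $(Q,\tau)$, where $Q$ ranges over the children for which $\tau$ is an ordering of $N_G(Q)$;
\item if $\tau$ is an edge, that fact;
\item if $\tau$ is a single vertex, its colour and its position in $\sigma$, if any.
\end{itemize}
When there is nothing to record, the label is empty. Next we compute a \emph{code} for $(K,\sigma)$. It states whether $K$ is dense or sparse, and continues as follows.

If $K$ is dense, $\chi$ is local by Lemma~\ref{L:dense}. For each of the at most $(s+z)!$ orderings $\pi$ of $P$, construct the graph $\Sigma$ of Proposition~\ref{P:encode}. Compute its invariant using Proposition~\ref{P:colour} and the oracle. The code is the least value obtained.

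If $K$ is sparse, take $G[B]$ and colour each vertex by its label. For each ordering $\tau=(v_1,\dots,v_j)$ of the neighbourhood of a child, add a vertex of colour $\chi(\tau)$. Join it to each $v_i$ by a path of length two whose middle vertex has colour $i$. Use disjoint palettes for the three kinds of vertices. This graph determines the labelled bag up to isomorphism. It is a subgraph of a clique-sum of the torso of $B$ with cliques of at most $2s$ vertices, so it has no $K_{3s}$-minor. The code is its invariant, computed by Proposition~\ref{P:colour} and Theorem~\ref{T:minor}.

At the end of round $m$, sort the distinct codes of that round. The type of $(K,\sigma)$ consists of $m$ and the rank of its code. Types are thus short, and codes have length $f(H)\,n^{O(1)}$. The output consists of the sorted lists of all rounds and the multiset of types of the components of $G$.

Every step is canonical, so isomorphic graphs give the same output. Conversely, suppose $G$ and $G'$ give the same output. We show by induction on $|K|$ that if $(K,\sigma)$ in $G$ and $(K',\sigma')$ in $G'$ have the same type, then there is an isomorphism from $G[N_G[K]]$ to $G'[N_{G'}[K']]$ taking $\sigma$ to $\sigma'$.

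The two pairs have the same code, so there is an isomorphism $\alpha$ of their labelled bags. It preserves colours and edges, and takes $\sigma$ to $\sigma'$. For each set $U$ that is the neighbourhood of a child of $K$, fix an ordering $\tau$ of $U$. Since $\alpha$ preserves labels, the children $Q$ with neighbourhood $U$ can be matched with the children $Q'$ with neighbourhood $\alpha(U)$, so that $(Q,\tau)$ and $(Q',\alpha(\tau))$ have the same type. Every child of $K'$ is matched in this way. By induction, $\alpha$ extends over each matched pair. There are no edges between different children, so the extensions combine to the required isomorphism. Applying this to the components gives $G\cong G'$.
\end{proof}

The main result follows.

\begin{theorem}\label{T:main}
There are a function $f$ and oracle algorithms with the following properties. The input includes a graph $H$, we put $d=\max\{\Delta(H)-1,3\}$, and the other input graphs have $n$ vertices and contain no subdivision of $H$.
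\begin{enumerate}
\item Isomorphism is decided in time $f(H)\,n^{O(1)}$, given an oracle for isomorphism of graphs of maximum degree at most $d$.
\item A canonical form is computed in time $f(H)\,n^{O(1)}$, given an oracle for a canonical form of graphs of maximum degree at most $d$.
\end{enumerate}
In both cases, the graphs given to the oracle have at most $f(H)\,n\log n$ vertices.
\end{theorem}
\begin{proof}
For (1), run the algorithm of Proposition~\ref{P:invariant} on both inputs, keeping one common list of all queries. Answer each query with the position of the first isomorphic graph in the list. On the graphs that occur, this is a complete invariant. It costs quadratically many calls to the isomorphism oracle. The inputs are isomorphic exactly when the two outputs agree.

For (2), Proposition~\ref{P:invariant} gives a complete invariant of coloured graphs. We turn it into a canonical form by the method of Gurevich~\cite{Gur}. For $i=1,\dots,n$, try adding the number $i$ to the colour of each vertex not yet numbered, and keep a choice with the least invariant. By induction on $i$, isomorphic inputs give isomorphic partially numbered graphs. So the final numbering defines a canonical form.
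\end{proof}

Combining this with Theorem~\ref{T:degree} gives the following.

\begin{corollary}\label{C:time}
Let $d=\max\{\Delta(H)-1,3\}$. Graphs with no subdivision of $H$ can be canonised in time $f(H)\,n^{O(d)}$, and tested for isomorphism in time $f(H)\,n^{\polylog d}$. With the algorithm of~\cite{HJ}, the latter bound becomes $f(H)\,n^{O(\log d)}$.
\end{corollary}

The graphs in $\C_d$ are exactly those with no subdivision of $K_{1,d+1}$. So the reduction also runs in the other direction.

\begin{corollary}
$\GI$ is $\FPT$ parameterized by an excluded topological minor if, and only if, it is $\FPT$ parameterized by maximum degree. The same holds for canonisation.
\end{corollary}

Proposition~\ref{P:exclude} returns us to distance parameters, with no change in the value of $d$.

\begin{corollary}
Let $\C$ be a class of graphs with no subdivision of $H$. The bounds of Corollary~\ref{C:time}, with $f(H,k)$ in place of $f(H)$, hold for graphs of $\C$-tree width at most $k$. In particular, canonisation is $\FPT$ parameterized by elimination distance to $\C$.
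\end{corollary}

When the target class has bounded degree, the algorithm of~\cite{LPPS2} can be avoided. The next theorem therefore contains that of Bulian and Dawar, including the computability of the bound.

\begin{theorem}\label{T:computable}
There is a computable function $g$ such that, for $d\ge3$, graphs of $\C_d$-tree width at most $k$ can be canonised in time $g(k,d)\,n^{O(d)}$. They can be tested for isomorphism in time $g(k,d)\,n^{\polylog d}$, or $g(k,d)\,n^{O(\log d)}$ using~\cite{HJ}.
\end{theorem}
\begin{proof}
The \emph{double} $G^{(2)}$ of $G$ replaces each vertex by two adjacent \emph{twins} of the same colour, and each edge by all four edges between the two pairs. Group the vertices of a graph by colour and closed neighbourhood. Doubling doubles the size of each group and does not change which groups are adjacent. So $G^{(2)}$ determines $G$ up to isomorphism. As in the proof of Theorem~\ref{T:main}, it now suffices to compute a complete invariant of $G^{(2)}$.

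The double has $\C_{2d+1}$-tree width at most $2k+1$. By Proposition~\ref{P:exclude}, it excludes a subdivision of a graph of maximum degree at most $2d+2$, computable from $k$ and $d$. Apply Proposition~\ref{P:invariant} to it. The queries have maximum degree at most $2d+1$. The only bound not known to be computable arises at the sparse pieces.

Exchanging two twins is an automorphism, and bags are canonical. By induction down the decomposition, every piece and every bag is therefore a union of twin pairs. So the torso of a sparse bag is the double $T^{(2)}$ of some graph $T$.

Suppose $T$ had a $3s\times3s$ grid minor. For each $i$, take the first copy of row $i$ together with the second copy of column $i$. These sets form a $K_{3s}$-model in $T^{(2)}$, contrary to Lemma~\ref{L:sparse}. By the excluded grid theorem~\cite{RS5}, the tree width of $T$ is thus bounded by a computable function of $s$. The same then holds for $T^{(2)}$ and for the graph encoding the sparse bag. We can therefore use the tree width algorithm of Theorem~\ref{T:minor} for these pieces.
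\end{proof}

\section{Conclusion}

For graphs with no subdivision of $H$, the exponent of isomorphism testing and of canonisation depends, up to an absolute additive constant, only on $\Delta(H)$. For $\Delta(H)\ge4$ it is the exponent for graphs of maximum degree $\Delta(H)-1$. Any future improvement for bounded degree transfers to all these classes.

The main remaining question is whether $\GI$ is $\FPT$ parameterized by maximum degree. A computable bound in the minor-free case would make $f$ computable in Theorem~\ref{T:main}. Even then $f$ would be very large, so the algorithm of Neuen~\cite{Neuen} remains preferable when $H$ is large relative to $n$. It would be interesting to know whether the factor $f(H)$ can be made single-exponential in a polynomial of $|V(H)|$, while keeping an exponent that depends only on $\Delta(H)$.

\end{document}
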